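\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\vp}{\varepsilon}
\newcommand{\En}{\mathcal E}

\begin{document}

\title{The Haagerup invariant and the density of a random group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a random group with $m$ generators and relators of length $\ell$, at density $d$ in Gromov's model. We show that there is $d_0>1/4$ such that, for $1/4\le d\le d_0$, the Haagerup invariant is given with high probability by
\[
\Lambda(C^*_r(\Gamma))=(2m-1)^{(d-1/4)\ell/2}
\]
up to a factor polynomial in $\ell$. In particular, for given $m$ and $\ell$, the density in this range can be recovered from the von Neumann algebra of $\Gamma$, and also from its measure equivalence class.
\end{abstract}

\maketitle

\section{Introduction}

The Haagerup invariant $\Lambda(A)$ of a $C^*$--algebra $A$ is the infimum of the numbers $C$ such that the identity map of $A$ is a point norm limit of finite rank maps with completely bounded norm at most $C$. For a von Neumann algebra one uses normal maps and the point weak$^*$ topology. If $G$ is a discrete group, then $C^*_r(G)$ and the group von Neumann algebra $L(G)$ have the same invariant, written $\Lambda(G)$, \cite{H}, and measure equivalent groups have the same invariant (see \cite{CZ,V}).

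Several constructions are known to preserve $\Lambda$. For instance, Dykema and Smith proved this for extended Cuntz--Pimsner algebras, \cite{DS}. It is much harder to evaluate the invariant when it lies strictly between $1$ and $\infty$. The basic calculation is that of Cowling and Haagerup, \cite{CH}, who obtained the value $2n-1$ for lattices in $Sp(n,1)$, and so recovered $n$ from their von Neumann algebras. Ozawa showed that $\Lambda$ is finite for all hyperbolic groups, \cite{Oz}, but his proof does not determine its size.

The aim of this paper is an analogue of the Cowling--Haagerup theorem for random hyperbolic groups. Fix $m\ge2$ and $0<d<1/2$, and put $q=2m-1$. A \emph{random group at density} $d$, \cite{G}, is the quotient $\Gamma$ of the free group $\mathbb F_m$ by $N=\lfloor q^{d\ell}\rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length $\ell$. A statement holds \emph{with high probability} if its probability tends to $1$ as $\ell\to\infty$. With high probability $\Gamma$ is infinite and hyperbolic. Write
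\[
D=q^{(d-1/4)\ell}.
\]
We prove in Theorem \ref{main} that there are absolute constants $d_0>1/4$ and $C$ such that, for $d\le d_0$, with high probability
\begin{equation}\label{eq:main}
\ell^{-3}\max(1,D)^{1/2}\le\Lambda(\Gamma)\le\ell^{C}\max(1,D)^{1/2}.
\end{equation}
Distinct densities in $[1/4,d_0]$ therefore give groups which are not measure equivalent, and whose von Neumann algebras are not stably isomorphic (Theorem \ref{rigid}). We know of no earlier invariant of either kind that separates an interval of densities.

We recall the description of $\Lambda(G)$ by multipliers, \cite{H,BO}. The Schur norm $\|k\|_S$ of a kernel is the infimum of $\sup_x\|\xi(x)\|\sup_y\|\eta(y)\|$ over all Hilbert space factorizations $k(x,y)=\langle\xi(x),\eta(y)\rangle$. It is submultiplicative for the pointwise product, and does not increase when either variable is composed with a map. It is at most the supremum of the $\ell^2$--norms of the rows, and likewise of the columns. In particular, the indicator function of an equation $a(x)=b(y)$ has norm at most $1$. For a function $\phi$ on $G$, let $\|\phi\|_{cb}$ be the Schur norm of $\phi(x^{-1}y)$. Then $\Lambda(G)$ is the infimum of $\sup_i\|\phi_i\|_{cb}$ over nets of finitely supported functions converging pointwise to $1$.

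The density $1/4$ is also the threshold for property (T), by the work of Ashcroft \cite{A} and Oppenheim \cite{Op}. Our lower bound is a quantitative counterpart of Oppenheim's theorem. Like that theorem, it uses the fact that the relators outnumber the words of length $\ell/4$, and it belongs to the spectral method of \cite{Z,LS}. A multiplier need not come from a representation, and we use a stationary mean to compensate for this.

Most of the paper is devoted to the matching upper bound. As in \cite{Oz}, we estimate the multipliers $z^{|g|}$. The main technical device is Proposition \ref{corner}, which shows that, apart from polynomially many possibilities, a distance in $\Gamma$ depends on the presence or absence of a single relator.

\section{Results}

We begin with the lower bound, which is valid at all densities above $1/4$.

\begin{thm}\label{lower}
Let $1/4<d<1/2$. With high probability the following holds. If $(\phi_i)$ is a net of coefficients of unitary representations of $\Gamma$ without nonzero invariant vectors, and $\phi_i\to1$ pointwise, then $\sup_i\|\phi_i\|_{cb}\ge\ell^{-3}D^{1/2}$.
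\end{thm}

\begin{proof}
In this proof $C$ denotes constants depending only on $m$. Functions on $\Gamma$ are regarded as functions on $\mathbb F_m$, and $\phi(\kappa)$ denotes the integral of $\phi$ against a finitely supported measure $\kappa$. Let $\sigma_k$ be the uniform probability on the sphere $S_k$ of $\mathbb F_m$. Put
\[
n=\lceil\ell/2\rceil-1,\qquad n'=\ell-n>n,\qquad\lambda=(\ell/D)^{1/2},
\]
and write the $i$th relator as $u_iv_i$, where $|u_i|=n$ and $|v_i|=n'$.

Let $(w_i)$ be either of the families $(u_i)$, $(v_i)$, and let $k$ be the length of its words. The $w_i$ are independent, and their law has density $1+O(q^{-(\ell-k)})$ with respect to $\sigma_k$. Indeed, the number of completions of a word is an entry of the $(\ell-k+1)$th power of the matrix of allowed successions of letters. This matrix is symmetric, and its eigenvalues are $q$, on the constants, and $\pm1$.

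Write $w\in S_k$ as $g^{-1}h$ with $|g|=a=\lfloor k/2\rfloor$ and $|h|=b=k-a$, and define
\[
L_w=(\delta_g-\delta_h)(\delta_g-\delta_h)^*
\]
on $\ell^2(S_a\sqcup S_b)$. Then $L_w^2=2L_w$ and $\|\int L_w\,d\sigma_k\|\le Cq^{-\ell/4}$. The matrix Bernstein inequality, \cite[Theorem 1.4]{T}, states that independent centered self--adjoint $p\times p$ matrices with $\|X_i\|\le R$ and $\|\sum\mathbb EX_i^2\|\le v$ satisfy
\[
\mathbb P\Big(\Big\|\sum X_i\Big\|\ge t\Big)\le2p\exp\Big(\frac{-t^2/2}{v+Rt/3}\Big).
\]
We take $X_i=(L_{w_i}-\mathbb EL_{w_i})/N$, $R=2/N$ and $v=Cq^{-\ell/4}/N$. With high probability, both families then satisfy
\begin{equation}\label{eq:bern}
\Big\|\frac1N\sum_iL_{w_i}-\int L_w\,d\sigma_k(w)\Big\|\le C\lambda q^{-\ell/4}.
\end{equation}
The rest of the argument uses only \eqref{eq:bern}.

For a function $f$ on $\mathbb F_m$, put $(\kappa f)(x)=\int f(xg)\,d\kappa(g)$. By the Markov--Kakutani theorem there is a state $\mu$ on $\ell^\infty(\mathbb F_m)$ with $\mu(\sigma_1f)=\mu(f)$. The relation $2m\,\sigma_1\sigma_k=\sigma_{k-1}+q\sigma_{k+1}$ shows that $\sigma_k=P_k(\sigma_1)$ for polynomials satisfying $P_k(1)=1$ and $P_{k+1}'(1)\ge P_k'(1)+1$. Hence $\mu(\sigma_kf)=\mu(f)$ for all $k$. For a bounded Hilbert space valued function $\xi$, define
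\[
\En(\xi)=\mu\Big(x\mapsto\int\|\xi(xs)-\xi(x)\|^2\,d\sigma_1(s)\Big).
\]
The last letter of a uniform word of length $i$, together with the word preceding it, has law at most $2\sigma_1\times\sigma_{i-1}$. The triangle inequality along reduced words therefore gives
\begin{equation}\label{eq:path}
\mu\Big(x\mapsto\int\|\xi(xg)-\xi(x)\|^2\,d\sigma_a(g)\Big)\le2a^2\En(\xi).
\end{equation}

Now let $\phi$ be a function on $\Gamma$ with a bounded factorization $\phi(x^{-1}y)=\langle\xi(x),\eta(y)\rangle$. Put $\psi(w)=2\phi(1)-\phi(w)-\phi(w^{-1})$. For every $x$,
\[
\psi(g^{-1}h)=\langle\xi(xg)-\xi(xh),\eta(xg)-\eta(xh)\rangle.
\]
Tensor the operator in \eqref{eq:bern} with the identity, and evaluate its form on the functions $g\mapsto\xi(xg)-\xi(x)$ and $g\mapsto\eta(xg)-\eta(x)$. The value is $N^{-1}\sum\psi(w_i)-\psi(\sigma_k)$, which does not depend on $x$. Applying $\mu$ to the resulting bound, and using \eqref{eq:path}, we obtain
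\[
\Big|\frac1N\sum_i\psi(w_i)-\psi(\sigma_k)\Big|\le C\lambda\ell^2\En(\xi)^{1/2}\En(\eta)^{1/2}.
\]
Since $u_i=v_i^{-1}$ in $\Gamma$, we have $\psi(u_i)=\psi(v_i)$. Thus
\begin{equation}\label{eq:key}
|\phi(\sigma_n-\sigma_{n'})|\le C\lambda\ell^2\En(\xi)^{1/2}\En(\eta)^{1/2}.
\end{equation}

Let $\nu=(\sigma_0+\sigma_1)/2$. By stationarity of $\mu$,
\[
\mu(\|\xi\|^2)-\mu(\|\nu\xi\|^2)
=\mu\Big(\tfrac12\iint\|\xi(\cdot\,g)-\xi(\cdot\,h)\|^2\,d\nu(g)\,d\nu(h)\Big)\ge\tfrac14\En(\xi).
\]
Hence $\sum_{t\ge0}\En(\nu^t\xi)\le4\sup\|\xi\|^2$, and similarly for $\eta$. The pair $\nu^{\lfloor t/2\rfloor}\xi$, $\nu^{\lceil t/2\rceil}\eta$ factorizes a two--sided average of $\phi$, which is again a function on $\Gamma$. We apply \eqref{eq:key} to each of these pairs and use the commutativity of radial measures, to get
\begin{equation}\label{eq:sum}
\sum_{t\ge0}\big|\phi\big(\nu^t(\sigma_n-\sigma_{n'})\big)\big|\le C\lambda\ell^2\|\phi\|_{cb}.
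\end{equation}

There is a polynomial $Q$ with $\sigma_n-\sigma_{n'}=(1-\nu)Q(\nu)$, and
\[
Q(1)=2(P_{n'}'(1)-P_n'(1))\ge2.
\]
If a unitary representation $\pi$ has no nonzero invariant vectors, then $\pi(\nu)^t\to0$ strongly, because $0\le\pi(\nu)\le1$. So for $\phi=\phi_i$ the terms in \eqref{eq:sum} telescope, and $|\phi_i(Q(\nu))|\le C\lambda\ell^2\|\phi_i\|_{cb}$. The left side tends to $Q(1)$, and the result follows for large $\ell$.
\end{proof}

The next five results prepare for the upper bound. Until Theorem \ref{main} has been proved, we assume that
\[
d\le d_0=1/4+\vp/2,
\]
where $\vp>0$ is a small absolute constant. The constants implied by $O(\cdot)$ are independent of $\vp$, $d$, $m$ and $\ell$. Only finitely many of them occur, and $\vp$ is taken to be sufficiently small in terms of these. We put $K=\lceil\vp^{-2}\rceil$.

Let $\rho$ be the metric of the Cayley graph of $\Gamma$, and let
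\[
|x|=\rho(1,x),\qquad(x|y)_v=\tfrac12(\rho(v,x)+\rho(v,y)-\rho(x,y)).
\]
A \emph{face} is the subgraph traced by a closed path labelled by a relator. We write $e(\cdot)$ for the number of edges in a graph or set of edges. A finite set $Z$ of faces has cardinality $|Z|$, and in expressions such as $e(Z\setminus P)$ it stands for the union of its faces. Chains have coefficients in $\mathbb Z/2$, so $\partial Z$ consists of the edges lying on an odd number of faces of $Z$. The following statements hold with high probability, and we assume them from now on.

\begin{enumerate}
\item[(a)] A closed path of length $L$ is equal, as a chain, to $\partial Z$ for some $Z$ with $|Z|\le3L/\ell$.
\item[(b)] Every embedded cycle has length at least $(1-3\vp)\ell$.
\item[(c)] There is a positive integer $\delta=O(\ell)$ such that, on geodesics $[v,x]$ and $[v,y]$, the vertices at any distance $t\le(x|y)_v$ from $v$ are within $\delta$ of each other.
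\item[(d)] If $|Z|\le3K$, then $e(Z)\ge(3/4-3\vp/4)\ell|Z|$.
\item[(e)] A reduced word of length $k\le\ell$ occurs at most $\ell^4\max(1,q^{d\ell-k})$ times in the cyclic relators and their inverses.
\end{enumerate}

Ollivier proved that, for any fixed $\vp'>0$, with high probability every reduced van Kampen diagram with $F$ faces has perimeter at least $(1-2d-\vp')\ell F$, and that the hyperbolicity constant is at most $12\ell/(1-2d-\vp')^2$, \cite[Theorem 2, Corollary 4]{Ol}. This gives (a), (b) and (c). It follows from (b) that faces are embedded cycles, and that distances along a face exceed distances in $\Gamma$ by at most $3\vp\ell$. Call an embedded path of length at most $2\ell/5$ a \emph{short arc}. By (b), a short arc is the only geodesic between its ends, so two short arcs have connected or empty intersection.

Odrzyg\'o\'zd\'z's inequality, \cite{Od} (see also \cite[Section 2]{MP}), concerns complexes with a bounded number $F$ of faces, glued along a bounded number of paths, which map to the presentation complex locally injectively around edges. It states that with high probability each such complex has at least $(1-d-\vp')\ell F$ edges. Since a face is a union of three short arcs, it applies to the sets in (d).

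For (e), the number of relators containing a given word in a given position is binomial, with mean at most $q^{d\ell-k}$. It exceeds $\ell^2\max(1,q^{d\ell-k})$ with probability at most $2^{-\ell^2}$, and we sum over words and positions.

Two counting devices will be used repeatedly. For a set of faces $Z$ and a subgraph $P$, counting incidences between faces and edges gives
\begin{equation}\label{eq:count}
\ell|Z|\ge2e(Z\setminus P)-e(\partial Z\setminus P)+e(\partial Z\cap P).
\end{equation}
Also, once a base vertex is chosen, we say that an edge has \emph{level} $t$ if its ends are at distances $t$ and $t+1$ from that vertex. A cycle has an even number of edges of each level, whereas a geodesic from the base vertex has at most one. In particular, a face has at most $\ell/2$ edges on any geodesic.

The first proposition is a bound on parallel geodesics. Bounds of this kind were obtained by Gruber and Mackay in the triangular model, \cite{GM}, and by Tsai for $d<1/6$, \cite{Ts}.

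\begin{prop}\label{cut}
Let $x,v\in\Gamma$ and let $R\ge0$ be an integer. There is a set of at most $12$ vertices, all within $R+O(\ell)$ of $v$, which meets every geodesic from $x$ to a vertex of the ball $B(v,R)$.
\end{prop}

\begin{proof}
Put $L=72\delta$ and $t_0=\rho(x,v)-R-L$. If $t_0<0$, take $\{x\}$. Otherwise measure levels from $x$, and consider the directed graph formed by the portions of these geodesics between distances $t_0$ and $t_0+L$. By (c), each of its vertices is within $\delta$ of the corresponding vertex of a fixed geodesic $[x,v]$. By Menger's theorem, it suffices to exclude $13$ disjoint directed paths $\gamma_1,\dots,\gamma_{13}$ of length $L$ in this graph.

Given such paths, join the ends of $\gamma_1$ to the corresponding ends of each other $\gamma_i$ by geodesics of length at most $2\delta$. Fill the resulting closed path by a set $Z_i$ as in (a), and let $Z=\bigcup Z_i$, so that $|Z|=O(1)$. The \emph{degree} of an edge of $Z$ is the number of faces of $Z$ containing it. An edge of degree $1$ belongs to some $\partial Z_i$.

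Consider a level $t$ with $t_0+2\delta\le t<t_0+L-2\delta$. Form a graph whose vertices are the edges of $Z$ of level $t$, by pairing off these edges within each face. In the subgraph contributed by $Z_i$, the only vertices of odd degree are the edges of $\gamma_1$ and $\gamma_i$. Thus the edges of all $13$ paths lie in one component. On this component $\sum(\deg-2)\ge-2$, and all other edges of level $t$ have degree at least $2$.

Outside these levels there are at most $13\cdot8\delta$ edges of degree $1$. Hence
\[
\ell|Z|-2e(Z)=\sum(\deg-2)\ge-2L-104\delta=-248\delta.
\]
By (d) the left side is at most $-\ell|Z|/3$, while $\ell|Z|\ge13(L-4\delta)=884\delta$. This is a contradiction.
\end{proof}

Call a connected subgraph $P$ with $O(\ell/\vp)$ edges \emph{closed} if, for some $\tau=O(\vp)$,
\begin{equation}\label{eq:closed}
e(Z\setminus P)>(3/4-\tau)\ell|Z|
\end{equation}
whenever $Z$ is a nonempty set of at most $K$ faces, none contained in $P$. A subgraph is \emph{convex} if it contains all geodesics between its vertices. The construction below is related to the tiles of Mackay and Przytycki, \cite{MP}, which are also formed by absorbing overlaps longer than $\ell/4$.

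\begin{prop}\label{closure}
Every connected subgraph $\alpha$ with $O(\ell)$ edges is contained in a closed subgraph $A$, called a closure of $\alpha$, with the following properties.
\begin{enumerate}
\item[(i)] $A$ is obtained from $\alpha$ by adding $O(1/\vp)$ faces, and satisfies \eqref{eq:closed} with $\tau=\vp$ for sets of at most $K+2$ faces.
\item[(ii)] The union of $A$ with one or two faces, each having at least $\ell/4-O(\vp\ell)$ edges in $A$, is closed.
\end{enumerate}
Moreover, every closed subgraph $P$ is convex. If a face $f\not\subseteq P$ has at least $\ell/5$ edges in $P$, then $f\cap P$ is an arc of length at most $\ell/4+O(\vp\ell)$.
\end{prop}

\begin{proof}
Starting from $\alpha$, adjoin sets of faces which violate the inequality in (i) for as long as possible. By (d), such a set still violates the inequality when its components disjoint from the current graph are removed. We may thus keep the graph connected. If $W$ is the set of faces added so far, then
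\[
(3/4-3\vp/4)\ell|W|\le e(W)\le e(\alpha)+(3/4-\vp)\ell|W|,
\]
so $|W|=O(1/\vp)\le K$. Here (d) applies by induction, since a step adds at most $K+2$ faces. The process therefore stops, which proves (i). For (ii), apply (i) to $Z$ together with the new faces, and subtract the edges of the latter.

Next, let $P$ be any subgraph, and let $\gamma$ be a geodesic whose ends are joined by a path $\sigma$ in $P$. Fill $\gamma+\sigma$ as in (a), and let $Y$ consist of the faces of the filling which are not contained in $P$. Then $\partial Y$ agrees with $\gamma$ off $P$. Measure levels from the start of $\gamma$. For each edge of $\gamma\setminus P$, the cycle $\partial Y$ has another edge of the same level, and this edge lies in $P$. So $e(\partial Y\setminus P)\le e(\partial Y\cap P)$, and \eqref{eq:count} gives
\begin{equation}\label{eq:flux}
\gamma\subseteq P\cup Y,\qquad e(Y\setminus P)\le\ell|Y|/2.
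\end{equation}
If $P$ is closed, we can arrange that $|Y|=O(1/\vp)\le K$, and \eqref{eq:closed} then forces $Y$ to be empty. Thus $P$ is convex.

By convexity, each arc of $f$ complementary to $f\cap P$ is longer than $2\ell/5$, so there is only one. The length bound is \eqref{eq:closed} for $Z=\{f\}$.
\end{proof}

\begin{prop}\label{gate}
Let $P$ be closed. Let $\gamma_1,\gamma_2$ be geodesics from a common vertex $y$ which meet $P$ only at their final vertices $c_1,c_2$. Suppose that $\rho(c_1,c_2)=O(\ell)$, and that no face contained in $P$ passes through both $c_1$ and $c_2$. Then $\rho(c_1,c_2)\le\ell/3$.
\end{prop}

\begin{proof}
Let $L=M\ell$, where $M$ is a large absolute integer chosen below. The implied constants in this proof do not depend on $M$, and $\vp M$ may be assumed as small as we wish. Measure levels from $y$. Let $\gamma_i'$ be the part of $\gamma_i$ at distance at least $\max(0,\rho(y,c_1)-L)$ from $y$. By (c), the initial vertices of $\gamma_1'$ and $\gamma_2'$ are within $\delta$ of each other.

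Suppose that $\pi$ is a path of length $O(\ell)$ from $u_1\in\gamma_1'$ to $u_2\in\gamma_2'$, and let $\beta_i$ be the part of $\gamma_i$ from $u_i$ to $c_i$. Close up these paths by a geodesic $[c_1,c_2]\subseteq P$, fill, and discard the faces contained in $P$. This gives a set $Z$ of $O(M)$ faces, none contained in $P$, with
\[
\partial Z=\beta_1+\beta_2+\pi+\sigma.
\]
Here $\sigma$ is a chain in $P$ with boundary $c_1+c_2$, so $e(\sigma)\ge\rho(c_1,c_2)$. For every set $Z$ of this kind, \eqref{eq:count} and \eqref{eq:closed} give
\begin{equation}\label{eq:quad}
\ell|Z|/2+e(\sigma)\le e(\partial Z\cap(\beta_1\cup\beta_2))+e(\pi)+O(\vp L).
\end{equation}
If no face has edges on both $\beta_1$ and $\beta_2$, then the first term on the right is at most $\ell|Z|/2$, and so
\begin{equation}\label{eq:short}
\rho(c_1,c_2)\le e(\sigma)\le e(\pi)+O(\vp L).
\end{equation}
If, in addition, some face of $Z$ has no edge on $\beta_1\cup\beta_2$, this bound improves by $\ell/2$.

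Suppose first that some face $g$ contains vertices $u_1\in\gamma_1'$ and $u_2\in\gamma_2'$. Choose $g,u_1,u_2$ to minimize $e(\beta_1)+e(\beta_2)$. Then $g$ has no edge on either $\beta_i$, and no face has edges on both. The hypotheses imply that $g\not\subseteq P$. Let $\pi,\pi'$ be the two arcs of $g$ from $u_1$ to $u_2$, whose lengths add to $\ell$. If $Z$ serves for $\pi$, then $Z+g$ serves for $\pi'$, and one of these two sets contains $g$. Adding the two bounds gives $2\rho(c_1,c_2)\le\ell/2+O(\vp L)$, which suffices.

Now suppose that no face meets both $\gamma_1'$ and $\gamma_2'$. These paths then do not start at $y$, and have length $L+O(\ell)$. Let $\pi$ be a geodesic between their initial vertices. By \eqref{eq:quad} and \eqref{eq:short},
\[
\ell|Z|\le4L+O(\ell),\qquad e(\sigma)=O(\ell).
\]
Thus there are $L-O(\ell)$ levels at which $\partial Z$ consists exactly of an edge of $\beta_1$ and an edge of $\beta_2$. These edges lie on distinct faces $g_1,g_2\in Z$, so such a level accounts for at least four incidences between faces and edges. There are at most $4L+O(\ell)$ incidences in all. Hence at $L-O(\ell)$ of these levels there are exactly four, and then the second edges of $g_1$ and $g_2$ at that level coincide.

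We sum $\rho(\cdot,\beta_1)+\rho(\cdot,\beta_2)$ over these common edges. A face with $k$ edges on $\beta_i$, where $1\le k\le\ell/2$, contributes at most $(\ell-k)^2/4$ to the sum of the distances to $\beta_i$. Now $(\ell-k)^2\le\ell^2-3\ell k/2$, and the numbers $k$ add up to at least $2L-O(\ell)$. The total is therefore at most
\[
\tfrac14\big(\ell^2|Z|-3\ell L\big)+O(\ell^2)\le\ell L/4+O(\ell^2).
\]
For large $M$, one of the common edges yields a path of length at most $3\ell/10$ from $\gamma_1'$ to $\gamma_2'$. We finish by applying \eqref{eq:short} to that path.
\end{proof}

Let $A$ and $B$ be closures of connected subgraphs $\alpha$ and $\beta$ with $O(\ell)$ edges. A \emph{corner} of $(A,B)$ is a face $f$, contained in neither $A$ nor $B$, whose vertices can be numbered cyclically as $v_0,\dots,v_{\ell-1}$ so that
\begin{equation}\label{eq:shape}
f\cap A=[v_0,v_p],\qquad f\cap B=[v_s,v_r],\qquad0<s\le p<r,
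\end{equation}
and $r>\ell/2$. The brackets here denote arcs of $f$. We write $a=v_0$, $b=v_p$ and $c=v_r$, and call the remaining arc from $a$ to $c$, of length $\ell-r$, the \emph{outer arc}. Both arcs in \eqref{eq:shape} are shorter than $(1/4+\vp)\ell$, so
\begin{equation}\label{eq:size}
p=\ell/4+O(\vp\ell),\qquad s=\ell/4+O(\vp\ell),\qquad r=\ell/2+O(\vp\ell).
\end{equation}
Given $x,y\in\Gamma$, we say that the corner is \emph{active} if
\[
\rho(x,a)+(\ell-r)+\rho(c,y)<\rho(x,b)+\rho(b,y).
\]

\begin{prop}\label{corner}
{\rm(i)} If $\alpha$ meets $\beta$, then any vertex of $\alpha$ is joined to any vertex of $\beta$ by a geodesic which either lies in $A\cup B$, or traverses the outer arc of a corner from $a$ to $c$.

{\rm(ii)} For any $x,y\in\Gamma$, two active corners at distance $O(\ell)$ from each other are equal.
\end{prop}

\begin{proof}
Consider first two distinct faces $f,f'$ satisfying \eqref{eq:shape} and \eqref{eq:size}. Applying \eqref{eq:closed} to $A$ and $\{f,f'\}$ shows that $f\not\subseteq A\cup f'$. By Proposition \ref{closure}, $A\cup f'$ is closed and meets $f$ in an arc of length at most $\ell/4+O(\vp\ell)$. Thus
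\begin{equation}\label{eq:sep}
f\cap(A\cup f')\text{ is an arc extending }f\cap A\text{ by }O(\vp\ell)\text{ edges}.
\end{equation}
The same is true with $B$ in place of $A$. So $f\cap f'$ lies within $O(\vp\ell)$ of $b$ along $f$, and in particular misses the outer arc of $f$.

(i) Let $\gamma$ be a geodesic between the given vertices. Apply \eqref{eq:flux} with $P=A\cup B$ and a path $\sigma$ of length $O(\ell)$ in $\alpha\cup\beta$. Then $|Y|=O(1)$, a bound independent of $\vp$. We may suppose that $Y$ is nonempty. By \eqref{eq:closed} and \eqref{eq:flux},
\[
e(Y)\ge e(Y\setminus A)+e(Y\setminus B)-e(Y\setminus(A\cup B))>(1-2\vp)\ell|Y|.
\]
So only $O(\vp\ell)$ edges lie on more than one face of $Y$.

Let $f\in Y$. Apply \eqref{eq:flux} again, with the same filling, but with the other faces of $Y$ added to $P$. This shows that $f$ has at least $\ell/2-O(\vp\ell)$ edges in $A\cup B$. It has fewer than $(1/4+\vp)\ell$ edges in each of $A$ and $B$, so $f\cap A$ and $f\cap B$ are arcs of length $\ell/4+O(\vp\ell)$. The graphs $A\cup f$ and $B\cup f$ are convex, so their intersection $(A\cap B)\cup f$ is connected. As $A\cap B$ is nonempty, the two arcs meet. Hence $f$ satisfies \eqref{eq:shape} and \eqref{eq:size}.

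By the first paragraph, the interior vertices of the outer arcs have degree $2$ in $A\cup B\cup Y$. If $\gamma$ leaves $A\cup B$, it therefore contains a whole outer arc. By convexity it runs in $A$ as far as $a$, follows this arc, and continues from $c$ in $B$. Since $\gamma$ is a geodesic, $\ell-r\le r$. If the inequality is strict, the face is a corner. Otherwise we replace the outer arc by $[v_0,v_r]$ and obtain a geodesic in $A\cup B$.

(ii) An active corner satisfies $\rho(y,b)>\rho(y,c)+\ell-r-p$. Thus
\[
\rho(y,b)\ge\rho(y,c)+\ell/4-O(\vp\ell),\qquad\rho(y,a)\ge\rho(y,c)-O(\vp\ell).
\]
By (b), $\rho(b,c)\ge\ell/4-O(\vp\ell)$ and $\rho(a,c)\ge\ell/2-O(\vp\ell)$. So if $v\in\{a,b\}$ and $w$ lies on a geodesic $[y,c]$, then
\begin{equation}\label{eq:far}
2\rho(w,v)\ge\rho(y,v)+\rho(v,c)-\rho(y,c)\ge\ell/2-O(\vp\ell).
\end{equation}

Suppose that $f_1,f_2$ are distinct active corners at distance $O(\ell)$, with marked vertices $a_i,b_i,c_i$. The graph $P=A\cup f_1\cup f_2$ is closed. Let $\omega_i$ be the open arc of $f_i$ which lies outside $A$ and the other face. By \eqref{eq:sep}, it has length $3\ell/4+O(\vp\ell)$, contains $c_i$, and has its ends within $O(\vp\ell)$ of $a_i$ and $b_i$. The arcs $\omega_1,\omega_2$ are disjoint, and their vertices have degree $2$ in $P$.

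Let $c_i'$ be the first vertex of $P$ on a geodesic $[y,c_i]$. The rest of this geodesic lies in $P$, and avoids the ends of $\omega_i$ by \eqref{eq:far}. Hence $c_i'\in\omega_i$. A geodesic $[c_1',c_2']$ lies in $P$, and so passes through an end of $\omega_1$ and then an end of $\omega_2$. By \eqref{eq:far},
\[
\rho(c_1',c_2')\ge\ell/2-O(\vp\ell).
\]
A face in $P$ through both $c_1'$ and $c_2'$ would contain $\omega_1\cup\omega_2$, which has more than $\ell$ edges. We have thus contradicted Proposition \ref{gate}.
\end{proof}

The last preparatory result is a form of the argument in \cite{Oz}, and applies to any finitely generated group. For an integer $j\ge0$, let $k_j(x,y)$ be $1$ if $\rho(x,y)\le|x|+|y|-j$, and $0$ otherwise.

\begin{prop}\label{radial}
$\Lambda(\Gamma)\le\sup_j\|k_j\|_S$.
\end{prop}

\begin{proof}
Suppose that $\kappa>\sup_j\|k_j\|_S$, and factorize $k_j$ by functions $\xi_j,\eta_j$ bounded by $\kappa^{1/2}$. We may take $\xi_j(x)=\eta_j(x)=0$ when $2|x|<j$. For $0<|z|<1$, put $c_0=1$ and $c_j=z^{-j}-z^{1-j}$ for $j\ge1$. Then
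\[
z^{\rho(x,y)}=z^{|x|+|y|}\sum_{j\ge0}c_jk_j(x,y),\qquad
|z|^{2|x|}\sum_{j\le2|x|}|c_j|\le\frac{|1-z|}{1-|z|}.
\]
Taking a weighted direct sum of the factorizations, we see that $\phi_z(g)=z^{|g|}$ satisfies $\|\phi_z\|_{cb}\le\kappa|1-z|/(1-|z|)$. By Cauchy's formula, the norm of the indicator function of the sphere of radius $n$ grows subexponentially in $n$. So for $0<z<1$, the function $\phi_z$ has norm at most $\kappa$ and is a norm limit of finitely supported functions. Now let $z\to1$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
There are absolute constants $d_0>1/4$ and $C$ with the following property. If $m\ge2$ and $0<d\le d_0$, then with high probability a random group $\Gamma$ at density $d$ satisfies
\[
\ell^{-3}\max(1,D)^{1/2}\le\Lambda(\Gamma)\le\ell^C\max(1,D)^{1/2},
\]
where $D=(2m-1)^{(d-1/4)\ell}$.
\end{thm}

\begin{proof}
Finitely supported functions are coefficients of the regular representation. So the lower bound follows from Theorem \ref{lower} when $d>1/4$, and it is trivial otherwise.

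For the upper bound, we fix $j$ and estimate $\|k_j\|_S$. In what follows, \emph{bounded} means bounded in terms of $\vp$, and \emph{polynomial} means at most $\ell^C$ for large $\ell$, with $C$ bounded. Put $n=\lfloor j/2\rfloor$ and $T=|x|+|y|-j$. We need only consider $|x|,|y|\ge n$. Choose a geodesic $[1,x]$ for each $x$, and let $\bar x$ be its vertex at distance $n$ from $1$.

Suppose that $k_j(x,y)=1$. Then $(x|y)_1\ge n$, so $\rho(\bar x,\bar y)\le\delta$. We claim that some vertex $w$ within $2\delta+1$ of $\bar x$ satisfies
\begin{equation}\label{eq:wit}
\rho(x,w)+\rho(w,y)\le T.
\end{equation}
If $(x|y)_1\ge n+\delta+1$, take the vertex of $[1,x]$ with $|w|=n+\delta+1$. Otherwise take the vertex of a geodesic $[x,y]$ at distance $\lfloor(1|y)_x\rfloor$ from $x$. In both cases the claim follows from (c).

Using Proposition \ref{cut}, choose a set $C(x)$ for the geodesics from $x$ to $B(\bar x,3\delta+1)$, and a set $C'(x)$ for those from $1$ to $B(\bar x,\delta)$. Let $\alpha(x)$ be the union of geodesics from $\bar x$ to the points of these two sets, one for each point, together with the last $O(\ell)$ edges of $[1,\bar x]$. If $\rho(\bar x,\bar y)\le\delta$, then $[1,\bar y]$ meets $C'(x)$ within $O(\ell)$ of $\bar y$. With a suitable choice of the constant, $k_j(x,y)=1$ therefore implies that $\alpha(x)$ meets $\alpha(y)$. By the claim, it also implies that
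\begin{equation}\label{eq:via}
\rho(x,u)+\rho(u,u')+\rho(u',y)\le T\quad\text{for some }u\in C(x),\ u'\in C(y).
\end{equation}
Fix $R=O(\ell)$ such that, in this situation, every geodesic $[u,u']$ lies in $B(\bar x,R)$.

Let $A(x)$ be a closure of $\alpha(x)$. Write it as a union of a bounded number of short arcs, with each point of $C(x)$ an end of one of them. Call a vertex \emph{special} for $(x,y)$ if it is an end of $I\cap J$, where $I$ and $J$ are among the chosen arcs of $A(x)$ and $A(y)$ respectively. A vertex of $A(x)\cap A(y)$ is special if it belongs to $C(y)$, or if it lies on an edge of $A(y)\setminus A(x)$. In particular, the vertex $b$ of any corner of $(A(x),A(y))$ is special.

Let $U(x,y)$ be $1$ if some special vertex $w$ satisfies \eqref{eq:wit}, and $0$ otherwise. Let $V(x,y)$ be the number of corners of $(A(x),A(y))$ for which
\begin{equation}\label{eq:V}
\rho(\bar x,a)\le R,\qquad\rho(x,a)+(\ell-r)+\rho(c,y)\le T.
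\end{equation}
We assert that
\begin{equation}\label{eq:dec}
k_j=U+(1-U)V.
\end{equation}
This is clear where $U=1$, so suppose that $U(x,y)=0$. Every corner counted by $V$ is then active, since $b$ is special. Hence $V(x,y)\le1$ by Proposition \ref{corner}(ii), and $V(x,y)=1$ implies $k_j(x,y)=1$. Conversely, if $k_j(x,y)=1$, apply Proposition \ref{corner}(i) to the vertices $u,u'$ in \eqref{eq:via}. The resulting geodesic cannot lie in $A(x)\cup A(y)$, for its last vertex in $A(x)$ would be special and would satisfy \eqref{eq:wit}. So it traverses a corner, which satisfies \eqref{eq:V}. This proves \eqref{eq:dec}.

It remains to estimate $U$ and $V$. Put $h_x(v)=\rho(x,v)-|x|+n$. This is an integer of modulus $O(\ell/\vp)$ for $v\in A(x)$, and \eqref{eq:wit} reads $h_x(w)+h_y(w)\le2n-j$.

Number the chosen arcs of each $A(x)$, and number the vertices along each arc. Consider the arcs $I$ of $A(x)$ and $J$ of $A(y)$ with given numbers. The indicator function of the event that the $i$th vertex of $I$ lies in $J$ is a sum of at most $\ell$ indicator functions of equations, so its Schur norm is at most $\ell$. Since $I\cap J$ is connected, its first vertex is the unique vertex of $I$ which lies in $J$ and is not immediately preceded by one that does. Sum over the positions of this vertex in $I$ and $J$, and over the values there of $h_x$ and $h_y$. We find that the indicator function of the event that this vertex exists and satisfies \eqref{eq:wit} has polynomial Schur norm. The same holds for the last vertex. Now $1-U$ is the product of the complements of a bounded number of such indicator functions, so $\|U\|_S$ is polynomial.

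For $V$, we may fix $p,s,r$ and the value of $h_x(a)$, at the cost of a polynomial factor. By Proposition \ref{closure}, $f\cap A(x)=[v_0,v_p]$ holds exactly when this arc lies in $A(x)$ and the two adjacent edges of $f$ do not. So the conditions involving $x$ depend on $f$ only through the path
\[
I=(v_{-1},\dots,v_{p+1}).
\]
For each $x$ they are met by polynomially many paths $I$, because the short arc $[v_0,v_p]$ is determined by its ends. Likewise, the conditions involving $y$ depend only on $J=(v_{s-1},\dots,v_{r+1})$, and are met by polynomially many $J$. Listing these paths for each $x$ and $y$, we bound the Schur norm of this part of $V$ by a polynomial multiple of $\|W\|_S$, where $W(I,J)$ is the number of numbered faces having $I$ and $J$ in the stated positions.

Together, $I$ and $J$ form a path of length greater than $\ell/2$, so $W\le\ell^4$ by (e). Since $p+(r-s)\ge r>\ell/2$, one of the two paths has length greater than $\ell/4$. By (e) again, either all row sums or all column sums of $W$ are at most $\ell^4\max(1,D)$. Hence
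\[
\|W\|_S\le\ell^4\max(1,D)^{1/2}.
\]
These estimates are uniform in $j$, and the theorem follows from \eqref{eq:dec} and Proposition \ref{radial}.
\end{proof}

\begin{thm}\label{rigid}
Let $1/4\le d\le d_0$ and $d<d'<1/2$. Let $\Gamma$ and $\Gamma'$ be random groups at densities $d$ and $d'$, with the same $m$ and $\ell$. With high probability the following hold.
\begin{enumerate}
\item[(i)] If $\mathcal M$ is a corner of a matrix algebra over $L(\Gamma)$, then the range of every homomorphism from $\Gamma'$ to the unitary group of $\mathcal M$ generates a purely atomic von Neumann algebra. In particular, $L(\Gamma')$ does not embed in any amplification of $L(\Gamma)$ of finite type.
\item[(ii)] $\Gamma$ and $\Gamma'$ are not measure equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\kappa=\ell^{-3}q^{(d'-1/4)\ell/2}$. By Theorems \ref{lower} and \ref{main}, with high probability $\Lambda(\Gamma)<\kappa\le\Lambda(\Gamma')$. This proves (ii).

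If (i) fails, we cut by a central projection to obtain a representation $\pi$ of $\Gamma'$ generating a diffuse algebra $\mathcal N$, with a faithful normal tracial state $\tau$. Because of the trace preserving conditional expectation, $\Lambda(\mathcal N)\le\Lambda(\Gamma)$. Choose normal finite rank maps $\Phi_i$ on $\mathcal N$ which converge to the identity, with $\sup_i\|\Phi_i\|_{cb}<\kappa$. Following \cite{H}, put
\[
\phi_i(g)=\tau\big(\Phi_i(\pi(g))\pi(g)^*\big).
\]
Then $\phi_i\to1$ pointwise. The formula
\[
\phi_i(x^{-1}y)=\tau\big(\pi(x)\Phi_i(\pi(x)^*\pi(y))\pi(y)^*\big)
\]
and the factorization theorem for completely bounded maps give $\|\phi_i\|_{cb}\le\|\Phi_i\|_{cb}$. As $\Phi_i$ is normal and of finite rank, $\phi_i$ is a coefficient of a multiple of $\pi\otimes\bar\pi$, where $\pi$ acts on $L^2(\mathcal N)$. This representation has no nonzero invariant vectors, since $\mathcal N$ is diffuse. That contradicts Theorem \ref{lower} for $\Gamma'$.
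\end{proof}

\section{Concluding remarks}

For $1/4\le d\le d_0$, Theorem \ref{main} may be read as a formula for the density in terms of the von Neumann algebra:
\[
d=\frac14+\frac{2\log\Lambda(L(\Gamma))}{\ell\log(2m-1)}+O\Big(\frac{\log\ell}{\ell}\Big)
\]
with high probability. By \cite{DS}, the same formula holds with $L(\Gamma)$ replaced by the extended Cuntz--Pimsner algebra of any full Hilbert bimodule over $C^*_r(\Gamma)$.

We have not determined the exponent at all densities. The lower bound in \eqref{eq:main} holds for every $d<1/2$, but the upper bound has been proved only for $d\le d_0$, and our argument gives a value of $d_0$ close to $1/4$. At larger densities one must allow for several active corners at once, and for shortcuts which use several faces. We do not know how far \eqref{eq:main} persists, or whether $\ell^{-1}\log\Lambda(\Gamma)$ converges to a strictly increasing function of $d$ on the whole interval $(1/4,1/2)$.

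The polynomial factors have not been optimized. For $d<1/6$, the group $\Gamma$ acts properly on a finite dimensional CAT(0) cube complex with high probability, \cite{OW}, and then $\Lambda(\Gamma)=1$ by \cite{GH,M}.

\end{document}
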